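\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newcommand{\C}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Lace}{\mathrm{Lace}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\HH}{\mathrm{HH}}

\title{The Graded Center of the Derived Category of a Projective Variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We first recall the characteristic morphism from Hochschild cohomology to the graded center of a derived category, which in general is neither injective nor surjective. We then prove that for a smooth projective variety of dimension $d$ in characteristic zero, the center is Hochschild cohomology over $\Q$ in all degrees below $d$, and is zero in all degrees above $d$. In characteristic $p$ it is topological Hochschild cohomology in degrees at most $d-d/p$. The proof turns central elements into traces, and shows that these factor through the $K$-theory of a square-zero extension. As an application, in characteristic zero and dimension at least 3, a first-order deformation which obstructs no perfect complex comes from a derivation of the ground field.
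\end{abstract}

\maketitle

\section{Introduction}

The center of a category consists of the natural transformations from its identity functor to itself. A derived category has a shift functor, so its center is graded: an element of degree $i$ is a family of morphisms $\eta_E\colon E\to E[i]$ which commutes with all morphisms and is compatible with the shift. For a variety $X$ we call the group of these families $Z^i(X)$.

However, the derived category is the homotopy category of an $\infty$-category, and this has a center of its own. There each naturality square must come with a chosen homotopy, each composable pair with a homotopy between homotopies, and so on. This second center is Hochschild cohomology, which can be calculated by geometry. Discarding the homotopies gives the `characteristic morphism' $\chi$ from Hochschild cohomology to the graded center, studied by Buchweitz and Flenner \cite{BF} and by Lowen \cite{Lowen}. The basic problem is to find its kernel and image. Can a coherent transformation vanish on every object? Can a transformation be natural without being coherent?

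Unfortunately, the known answers are mostly negative. An example of C\u{a}ld\u{a}raru shows that $\chi$ has a kernel for an elliptic curve, and Canonaco and Stellari \cite{CS} showed that natural transformations between Fourier--Mukai functors need not come from their kernels. Linckelmann \cite{Linck} constructed central elements from almost split triangles. Krause and Ye \cite{KY} computed the center in several hereditary cases, including that of the projective line, where it is infinite-dimensional. On the positive side, Rouquier \cite{Rouquier} compared $Z^0$ with the ring of functions, and for projective varieties this degree can be treated using Orlov's ample sequences \cite{Orlov}. We know of no earlier determination of the kernel and image of $\chi$ in a range of degrees $0<i<\dim X$.

Our main purpose is to show that in characteristic zero nothing goes wrong below the dimension of $X$. Figure 1 displays the outcome. Note that the graded center does not know which field we regard as the scalars. For example, a derivation of $\mathbb C$ gives a central element of degree 1 for complex projective space. So the Hochschild cohomology which appears is taken over $\Q$, or in arbitrary characteristic over the sphere spectrum. For varieties over $\overline\Q$ it is the usual one, and we obtain
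\[
Z^i(X)\cong\bigoplus_{a+b=i}H^a(X,\Lambda^bT_X)\qquad (i<\dim X).
\]

\begin{figure}[ht]
\begin{tabular}{|c|c|c|}\hline
degree & $Z^i(X)$ & $\chi$\\ \hline
$i<d$ & $\HH^i(X/\Q)$ & bijective\\ \hline
$i=d$ & larger than the image of $\chi$ & never onto, not always injective\\ \hline
$i>d$ & $0$ & zero\\ \hline
\end{tabular}
\caption{The center of a smooth projective $d$-fold in characteristic zero}
\end{figure}

\subsection{Central Elements as Traces}

Let $X$ be smooth of dimension $d$. By Serre duality, a morphism $E\to E[i]$ is a linear functional on the morphisms $f\colon E\to E\otimes M$, where $M=\omega_X[d-i]$. Naturality says precisely that these functionals form a trace. So we wish to classify traces.

A trace need not be additive on exact sequences. For ordinary endomorphisms, one can take the trace on the part of an object formed by the summands isomorphic to a fixed indecomposable. This is the source of the incoherent elements in degree $d$. But when $i<d$, every $f$ is nilpotent, and we show by an argument akin to Fitting's lemma that this forces every trace to be additive.

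An additive trace is a function on a Grothendieck group, namely that of a square-zero extension of $X$. By the theorem of Dundas and McCarthy \cite{DM}, the first derivative of the $K$-theory of such extensions is topological Hochschild homology. It remains to see that the higher derivatives contribute nothing linear to $K_0$. Here we use the calculation of the Taylor tower by Lindenstrauss and McCarthy \cite{LM}.

\subsection{Applications to Deformation Theory}

A class $\alpha\in\HH^2(X/k)$ describes a first-order deformation of the category of sheaves on $X$, and $\chi(\alpha)_E\in\Ext^2(E,E)$ is the obstruction to deforming $E$ along it \cite{Lowen}. Thus the kernel of $\chi$ consists of the deformations which no object can detect. Curves and surfaces may have many of these. In higher dimensions we find only those obtained by differentiating the coefficients of the equations of $X$ along a derivation of $k$ (Corollary~\ref{deform}).

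\subsection{Applications to Calabi--Yau Categories}

Our theorem on traces needs no smoothness, and it passes to retracts. We thus obtain results for singular projective schemes, with depth replacing dimension, and for Calabi--Yau components of derived categories (Corollary~\ref{cy}).

\section{Definitions}

Throughout, $k$ is a field and $X$ is a projective $k$-scheme of dimension $d\ge1$. We write $\C=\Perf(X)$ for the stable $\infty$-category of perfect complexes, $\map$ for mapping spectra, and $\Hom=\pi_0\map$. For smooth $X$ the homotopy category of $\C$ is $D^b(\mathrm{coh}\,X)$. Tensor products are derived. We write $\M_j$ for the $\infty$-category of complexes whose cohomology sheaves are coherent and vanish in degrees $>-j$. A spectrum is `$m$-connective' if its homotopy groups vanish below degree $m$.

\subsection{Centers}

\begin{defn}
Let $N^i(X)$ be the group of natural transformations $\eta_E\colon E\to E\otimes\OO[i]$ on the homotopy category of $\C$. The \textbf{graded center} $Z^i(X)\subseteq N^i(X)$ consists of those satisfying $\eta_{\OO[1]\otimes E}=1\otimes\eta_E$.
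\end{defn}

This is the customary rule $\eta_{E[1]}=(-1)^i\eta_E[1]$, with the sign absorbed in the symmetry of the tensor product.

\begin{defn}
The \textbf{topological Hochschild cohomology} of $X$ is the group of homotopy classes of natural transformations of $\infty$-functors, given by the end
\[
\THH^i(X)=\pi_0\int_{E\in\C}\map(E,E\otimes\OO[i]).
\]
The \textbf{characteristic morphism} $\chi^i\colon\THH^i(X)\to Z^i(X)$ is given by projecting to the individual terms.
\end{defn}

In characteristic zero we can make this group explicit.

\begin{lma}\label{hkr}
If $X$ is smooth and $k$ has characteristic zero, then
\[
\THH^i(X)=\HH^i(X/\Q)\cong\bigoplus_{a+b=i}\Ext^a_X(\Omega^b_{X/\Q},\OO_X).
\]
The map $\HH^i(X/k)\to\HH^i(X/\Q)$ is induced by the quotient maps $\Omega^b_{X/\Q}\to\Omega^b_{X/k}$. In particular it is bijective if $k$ is algebraic over $\Q$.
\end{lma}

\begin{proof}
Since $\Q$ is a localization of the sphere spectrum, exact functors on $\C$ and their transformations are automatically $\Q$-linear. So by \cite{Toen}, $\THH^i(X)=\Ext^i(\Delta_*\OO,\Delta_*\OO)$, computed on $X\times_\Q X$. The cotangent complex of $X$ over $\Q$ is the flat module $\Omega^1_{X/\Q}$. The Hochschild--Kostant--Rosenberg theorem \cite{TV} therefore gives $L\Delta^*\Delta_*\OO\simeq\bigoplus_b\Omega^b_{X/\Q}[b]$, and we conclude by adjunction. The same argument works over $k$, and the decomposition is natural in the base.
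\end{proof}

\subsection{Traces}

Each center has a dual notion. Let $M$ be a quasicoherent complex on $X$.

\begin{defn}
The \textbf{trace group} $T(M)$ is the quotient of $\bigoplus_{E\in\C}\Hom(E,E\otimes M)$ by the relations
\begin{equation}\label{cyc}
[g\circ u]=[(u\otimes1)\circ g]\qquad\text{for } u\colon E\to E',\quad g\colon E'\to E\otimes M.
\end{equation}
The \textbf{topological Hochschild homology} with coefficients in $M$ is the coend
\[
\THH(X,M)=\int^{E\in\C}\map(E,E\otimes M).
\]
The maps from the individual terms define $\tau_M\colon T(M)\to\pi_0\THH(X,M)$.
\end{defn}

Both groups are $k$-vector spaces, and $T$ is an additive functor of $M$. It does not matter whether the coend is taken in the plain or the spectrally enriched sense, since the integrand is exact in each variable.

Let $\omega^\bullet$ be the dualizing complex of $X$ over $k$, and write $V^\vee$ for the $k$-linear dual of $V$.

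\begin{lma}\label{dual}
Let $M=\omega^\bullet[-i]$. There are isomorphisms
\[
N^i(X)\cong T(M)^\vee,\qquad \THH^i(X)\cong(\pi_0\THH(X,M))^\vee
\]
under which $\chi^i$ becomes $\tau_M^\vee$. The subspace $Z^i(X)$ corresponds to the functionals which change sign when $f$ is replaced by $f[1]$.
\end{lma}

\begin{proof}
For perfect $E,E'$ the complex $\map(E,E')$ has finite-dimensional total cohomology. Grothendieck duality thus gives an equivalence
\[
\map(E,E'\otimes\OO[i])\simeq\map(E',E\otimes M)^\vee
\]
of $\infty$-functors on $\C^{\rm op}\times\C$. Dualizing turns coends into ends, which gives the second isomorphism.

Taking $E'=E$, an arbitrary family $(\eta_E)$ is the same as a functional on $\bigoplus_E\Hom(E,E\otimes M)$. On the two sides of \eqref{cyc}, this functional takes the values obtained by pairing $g$ with $(u\otimes1)\eta_E$ and with $\eta_{E'}u$. The pairing is perfect, so the functional descends to $T(M)$ exactly when $\eta$ is natural. The projections from the end are dual to the maps into the coend, so $\chi^i=\tau_M^\vee$. Lastly, the pairing is composition followed by the trace of a perfect complex, and shifting changes the sign of this trace.
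\end{proof}

\section{The Universal Trace}

Fix $j\ge1$. We now compare $T(M)$ with Hochschild homology for $M\in\M_j$. There are three steps. We show that $T(M)$ is a quotient of a Grothendieck group, we estimate the Taylor tower of the corresponding $K$-theory, and we dispose of its higher layers.

\subsection{Additivity}

Let $\Lace(M)$ be the stable $\infty$-category of pairs $(E,f)$ with $E\in\C$ and $f\colon E\to E\otimes M$. A morphism is a map of the underlying objects together with a homotopy making the evident square commute.

\begin{lma}\label{add}
Let $M\in\M_1$. For every fiber sequence $(A,a)\to(E,f)\to(B,b)$ in $\Lace(M)$ we have $[f]=[a]+[b]$ in $T(M)$.
\end{lma}

\begin{proof}
Regard $E\to B$ as an object $\mathbf E$ of the arrow category of $\C$. The sequence then amounts to a morphism $\mathbf f\colon\mathbf E\to\mathbf E\otimes M$. The three exact functors `fiber', `source' and `target' send $\mathbf f$ to $a$, $f$ and $b$. Put $\delta(\mathbf f)=[f]-[a]-[b]$.

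We may assume that $M$ is perfect. Indeed, resolve $M$ by vector bundles in degrees $\le-1$, and let $M_0\to M$ be the inclusion of the terms in degrees $>-m$. Its cone lies in $\M_m$. Since $X$ has finite cohomological dimension, $\mathbf f$ lifts to $\mathbf E\otimes M_0$ for large $m$, and $\delta$ is natural in $M$.

Let $M^*$ be the dual of $M$, and put $B'=B\otimes M^*$. Let $v\colon B'\to B$ be the adjoint of $b$, and let $s\colon B\to B'\otimes M$ be given by coevaluation. Then $b\simeq(v\otimes1)s$. Let $\mathbf E'$ be the arrow $E\times_BB'\to B'$, and let $\mathbf v\colon\mathbf E'\to\mathbf E$ be the pullback square. Then $\mathbf v\otimes1$ is again a pullback square. By its universal property, the factorization of $b$ extends to a factorization
\[
\mathbf f\simeq(\mathbf v\otimes1)\circ\mathbf g,\qquad\mathbf g\colon\mathbf E\to\mathbf E'\otimes M.
\]
Put $\mathbf f'=\mathbf g\circ\mathbf v\colon\mathbf E'\to\mathbf E'\otimes M$. Applying each of our three functors and then \eqref{cyc}, we see that $\delta(\mathbf f')=\delta(\mathbf f)$.

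The new arrow has fiber $A$ and target $B\otimes M^*$. After $r$ repetitions we reach an arrow with fiber $A$ and target $B\otimes(M^*)^{\otimes r}$, whose connecting morphism lies in
\[
\Hom(B\otimes(M^*)^{\otimes r},A[1])=H^1(X,B^*\otimes A\otimes M^{\otimes r}).
\]
Since $M^{\otimes r}\in\M_r$, this group vanishes for large $r$.

So it suffices to treat the case where the underlying sequence splits. Then $f$ is a triangular matrix with diagonal entries $a$ and $b$. By \eqref{cyc}, the diagonal entries contribute $[a]$ and $[b]$, and the remaining entry contributes zero.
\end{proof}

\subsection{The Taylor Tower}

For $M\in\M_1$, let $X_M$ be the spectral scheme with the same underlying space as $X$, whose structure sheaf is the split square-zero extension $\OO\oplus M[-1]$. This is the pullback of $\OO\to\OO\oplus M\leftarrow\OO$, and both maps are isomorphisms on $\pi_0$. So Milnor patching \cite[\S16.2]{SAG} identifies a perfect complex on $X_M$ with a perfect complex $E$ on $X$, together with an automorphism of $E\otimes(\OO\oplus M)$ reducing to the identity. That is,
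\[
\Perf(X_M)\simeq\Lace(M).
\]
Using nonconnective $K$-theory, define a reduced functor from $\M_j$ to spectra by
\[
F(M)=\mathrm{fib}\big(K(X_M)\to K(X)\big).
\]
As $X$ is a retract of $X_M$, the group $\pi_0F(M)$ is generated by the differences $[(E,f)]-[(E,0)]$. By Lemma~\ref{add}, sending such a difference to $[f]$ defines a natural surjection
\[
q\colon\pi_0F(M)\to T(M).
\]

Let $P_nF$ be the $n$-excisive approximation of $F$, and let $D_nF$ be the fiber of $P_nF\to P_{n-1}F$; see \cite{Goodwillie} and \cite[\S6.1]{HA}. We need three results from the literature.

\begin{enumerate}
\item[(K1)] For any $M$ there is a natural trace map from the connective $K$-theory of $\Lace(M)$ to $\THH(X,M)$, sending the class of $(E,f)$ to $\tau_M[f]$. It identifies $\THH(X,M)$ with the colimit of the spectra $\Omega^n\widetilde K(\Lace(M[n]))$, where $\widetilde K$ is the fiber of the map to $K(\C)$. This is the theorem of Dundas and McCarthy \cite{DM}, as extended to stable $\infty$-categories by Harpaz, Nikolaus and Saunier \cite{HNS}.

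\item[(K2)] Nonconnective $K$-theory satisfies Zariski descent on quasicompact quasiseparated spectral schemes \cite{TT}, \cite[Appendix A]{CMNN}. For a connective ring spectrum, its groups in degrees $\le0$ depend only on $\pi_0$ and are unchanged by square-zero extensions \cite[\S9]{BGT}.

\item[(K3)] Let $R$ be a ring. The Taylor tower of $M\mapsto\mathrm{fib}(K(R\oplus M[-1])\to K(R))$ converges on 1-connective bimodules, and its $n$th layer is $\THH(R;M^{\otimes_Rn})_{hC_n}$ \cite{LM}.
\end{enumerate}

Passing to connective covers does not change the colimit in (K1). So $P_1F(M)\simeq\THH(X,M)$, and the map $\pi_0F(M)\to\pi_0P_1F(M)$ is $\tau_M\circ q$.

\begin{lma}\label{conn}
For $M\in\M_j$, the spectrum $D_nF(M)$ is $(nj-d)$-connective, and the fiber of $F(M)\to P_nF(M)$ is $((n+1)j-d)$-connective.
\end{lma}

\begin{proof}
Cover $X$ by $d+1$ affine open sets, the complements of hypersurfaces with no common point. Their intersections are affine. By (K2), $F$ is the limit of a punctured $(d+1)$-cube of functors of the kind in (K3), each precomposed with restriction to an open set. Forming $P_n$ commutes with finite limits, and with precomposition by functors preserving finite colimits.

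On an affine open set, the $n$th layer in (K3) is $nj$-connective. By convergence, the fiber of the map to the $n$th approximation is $(n+1)j$-connective. The limit over a punctured $(d+1)$-cube lowers connectivity by at most $d$.
\end{proof}

\subsection{Linearization}

Let $G$ be a functor from $\M_j$ to abelian groups. Let $p_a$ be the projection of $M^{\oplus n}$ which kills the $a$th summand and fixes the rest. The idempotent
\[
e=\prod_{a=1}^n\big(1-G(p_a)\big)
\]
acts on $G(M^{\oplus n})$, naturally in $G$, and its image is the $n$th cross-effect of $G$. Thus $e=0$ if $G$ is additive and $n\ge2$. Also $e=0$ if $G=\pi_mP_{n-1}F$, since an $(n-1)$-excisive functor has zero $n$th cross-effect. Write $\Delta\colon M\to M^{\oplus n}$ for the diagonal and $\nabla\colon M^{\oplus n}\to M$ for the sum.

\begin{lma}\label{cross}
Let $M\in\M_j$. Suppose that $n!$ is invertible in $k$, or that $nj\ge d$. Then:
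\begin{enumerate}
\item[(a)] $\nabla_*e\colon\pi_0D_nF(M^{\oplus n})\to\pi_0D_nF(M)$ is surjective;
\item[(b)] $e\Delta_*\colon\pi_{-1}D_nF(M)\to\pi_{-1}D_nF(M^{\oplus n})$ is injective.
\end{enumerate}
\end{lma}

\begin{proof}
Let $\Theta$ be the $n$th cross-effect of $D_nF$, evaluated at $(M,\dots,M)$. It is the retract of $D_nF(M^{\oplus n})$ whose homotopy groups are the image of $e$. By the classification of homogeneous functors, the cross-effect is linear in each variable, and $\nabla$ induces an equivalence $\Theta_{h\Sigma_n}\simeq D_nF(M)$.

If $nj\ge d$, then $\Theta$ is connective by Lemma~\ref{conn}. Its homotopy orbits therefore have zero $\pi_{-1}$, and their $\pi_0$ is a quotient of $\pi_0\Theta$. This gives both claims.

If $n!$ is invertible in $k$, it acts invertibly on $M$, and hence by multilinearity on $\Theta$. So $\pi_*D_nF(M)$ is the group of coinvariants of $\pi_*\Theta$, and the endomorphism $m\cdot1_M$ acts on it by $m^n$. Expanding $e$, we get
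\[
\nabla_*e\Delta_*=\sum_{m=0}^n(-1)^{n-m}\binom nm m^n=n!.
\]
This is invertible, which again gives both claims.
\end{proof}

Assembling the three steps, we obtain the following.

\begin{thm}\label{trace}
Let $j\ge1$ and $M\in\M_j$. If $k$ has characteristic $p>0$, assume that $pj\ge d$. Then $\tau_M\colon T(M)\to\pi_0\THH(X,M)$ is an isomorphism.
\end{thm}

\begin{proof}
Lemma~\ref{cross} applies for every $n\ge2$ and every object of $\M_j$. Indeed, if $n!$ vanishes in $k$ then $n\ge p$, so $nj\ge d$.

First we show that $\pi_0F\to\pi_0P_nF$ is surjective for all $n\ge1$. For large $n$ it is bijective, by Lemma~\ref{conn}. So it suffices to show that the boundary map
\[
\partial\colon\pi_0P_{n-1}F(M)\to\pi_{-1}D_nF(M)
\]
vanishes for $n\ge2$. By naturality $e\Delta_*\partial=\partial e\Delta_*$, and this is zero because $e=0$ on $\pi_0P_{n-1}F$. Thus $\partial=0$ by Lemma~\ref{cross}(b). Taking the first approximation, we see that $\tau_Mq$ is surjective, and hence so is $\tau_M$.

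Next let $I_n$ be the kernel of $\pi_0F(M)\to\pi_0P_{n-1}F(M)$. We show by descending induction that $q(I_n)=0$ for $n\ge2$. For large $n$ we have $I_n=0$.

Let $x\in I_n$. Its image in $\pi_0P_nF(M)$ comes from $\pi_0D_nF(M)$. By Lemma~\ref{cross}(a), this image equals $\nabla_*ey$ for some $y\in\pi_0P_nF(M^{\oplus n})$. By the previous paragraph, $y$ lifts to some $z\in\pi_0F(M^{\oplus n})$. Then $x-\nabla_*ez$ lies in $I_{n+1}$, so by induction
\[
q(x)=q(\nabla_*ez)=\nabla_*e\,q(z).
\]
The right side is zero, since $T$ is an additive functor and $n\ge2$.

Now $I_2$ is the kernel of $\tau_Mq$. Since $q$ is surjective and kills $I_2$, the map $\tau_M$ is injective.
\end{proof}

\section{Computing the Center}

Let $c$ be the least depth of a local ring of $X$ at a closed point. For $X$ smooth of pure dimension $d$ we have $c=d$.

\begin{thm}\label{main}
Let $X$ be a projective scheme of dimension $d\ge1$ over a field $k$.
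\begin{enumerate}
\item In characteristic zero, $\chi^i\colon\THH^i(X)\to Z^i(X)$ is an isomorphism for all $i<c$.
\item In characteristic $p$, it is an isomorphism for all $i\le c-d/p$.
\end{enumerate}
In these ranges $N^i(X)=Z^i(X)$, so compatibility with the shift is automatic. If moreover $X$ is smooth of pure dimension $d$, then in every characteristic:
\begin{enumerate}
\item[(3)] $Z^i(X)=0$ for $i>d$;
\item[(4)] $\chi^d$ is not surjective.
\end{enumerate}
\end{thm}

\begin{proof}
By local duality $\omega^\bullet\in\M_c$, so $M=\omega^\bullet[-i]$ lies in $\M_j$ with $j=c-i$. In cases (1) and (2), Theorem~\ref{trace} applies to $M$. By Lemma~\ref{dual}, the composite $\THH^i(X)\to Z^i(X)\subseteq N^i(X)$ is then bijective.

For (3), we have $M=\omega_X[d-i]$ with $d-i<0$, and we show that $T(M)=0$. Let $f\colon E\to E\otimes M$, and let $m$ be the lowest degree in which $E$ has cohomology. Then $E\otimes M$ has cohomology only in degrees $>m$. So $f$ factors through the truncation $u\colon E\to E_{>m}$, which is perfect since $X$ is smooth. By \eqref{cyc}, $[f]$ is the class of a morphism $E_{>m}\to E_{>m}\otimes M$. Induction on the number of nonzero cohomology sheaves gives $[f]=0$.

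For (4) we use the dual form of the construction in \cite{Linck,KY}. Choose a closed point $x$, with residue field $\kappa$ and structure sheaf $\OO_x$. Choose also a generator $w$ of $\omega_X$ near $x$, and a $k$-linear map $\ell\colon\kappa\to k$ with $\ell(1)=1$. The derived category is Krull--Schmidt. Let $V(E)$ be the quotient of $\Hom(\OO_x,E)$ by the subspace of morphisms which are not split monomorphisms. This is a $\kappa$-vector space, functorial in $E$, whose dimension is the multiplicity of $\OO_x$ as a summand of $E$. Using $w$, we identify $V(E\otimes\omega_X)$ with $V(E)$. The finite sum
\[
\varphi(f)=\sum_n(-1)^n\,\ell\big(\mathrm{tr}_\kappa V(f[n])\big)
\]
respects \eqref{cyc} and changes sign under shifting. So it defines an element of $Z^d(X)$.

If this element were in the image of $\chi^d$, then $\varphi$ would factor through $\tau_{\omega_X}$, and so would be additive on exact sequences by (K1). Let $t_1,\dots,t_d$ be local parameters at $x$, and let $Q_r$ be the quotient of the local ring by $(t_1^r,t_2,\dots,t_d)$. Multiplication by $w$ is compatible with the exact sequence
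\[
0\to Q_2\to Q_3\to Q_1\to0.
\]
All three sheaves are indecomposable and $Q_1=\OO_x$. So $\varphi$ takes the values $0$, $0$, $1$, and is not additive.
\end{proof}

Together with Lemma~\ref{hkr}, this gives the formulas in the introduction. Injectivity can also fail as soon as $i=d$.

\begin{exa}
Let $X$ be a product of two non-isogenous elliptic curves over $\overline\Q$. Then $\omega_X\cong\OO$, and $\pi_0\THH(X,\OO)=\bigoplus_bH^b(X,\Omega^b_X)$ has dimension 6. Filter a pair $(E,f)$ by its cohomology sheaves, and then filter these so that $f$ acts by scalars on the quotients. By (K1), the image of $\tau_\OO$ is spanned by the traces of identity morphisms. These are Chern characters \cite{Cal}, and as $X$ has Picard number 2 they span a space of dimension 4. So $\chi^2$ has a 2-dimensional kernel.
\end{exa}

\begin{cor}\label{deform}
Let $X$ be a smooth, projective, geometrically connected variety of dimension at least 3 over a field $k$ of characteristic zero. A class $\alpha\in\HH^2(X/k)$ acts as zero on every perfect complex if and only if it is the Kodaira--Spencer class in $H^1(X,T_X)$ of a derivation of $k$. In particular, if $X$ is defined over a number field, every nonzero $\alpha$ obstructs some perfect complex.
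\end{cor}

\begin{proof}
By Theorem~\ref{main}, $\alpha$ acts as zero exactly when it maps to zero in $\HH^2(X/\Q)$. We examine the three summands in Lemma~\ref{hkr}. On $H^2(X,\OO)$ the map is the identity. On $H^0(X,\Lambda^2T_X)$ it is injective, because $\Omega^2_{X/\Q}\to\Omega^2_{X/k}$ is surjective. On $H^1(X,T_X)$ we use the sequence
\[
0\to\Omega^1_{k/\Q}\otimes_k\OO\to\Omega^1_{X/\Q}\to\Omega^1_{X/k}\to0.
\]
It shows that the kernel is the image of $\Hom(\Omega^1_{k/\Q}\otimes_k\OO,\OO)=\mathrm{Der}(k)$ under the boundary map, which is the Kodaira--Spencer map. If $X$ is defined over a number field, the sequence splits.
\end{proof}

\begin{cor}\label{cy}
Let $k$ have characteristic zero, and let $\mathcal A$ be an admissible subcategory of $\Perf(X)$. Suppose that $\mathcal A$ is Calabi--Yau of dimension $n$, in the sense that there is an equivalence of $\infty$-functors $\map(E,E')^\vee\simeq\map(E',E[n])$ on $\mathcal A^{\rm op}\times\mathcal A$. Then the characteristic morphism of $\mathcal A$ is an isomorphism in all degrees $i<n$.
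\end{cor}

\begin{proof}
Put $j=n-i$. The proof of Lemma~\ref{dual} shows that it suffices to compare the trace group of morphisms $E\to E[j]$ in $\mathcal A$ with the corresponding coend. Both are functorial for exact functors, and $\mathcal A$ is a retract of $\C$ by such functors. So the comparison map is a retract of $\tau_{\OO[j]}$, which is an isomorphism by Theorem~\ref{trace}.
\end{proof}

\section{Conclusions}

For smooth projective varieties in characteristic zero, the graded center is now known in every degree but one. We end with three questions which our arguments leave open.

1) We have not computed $Z^d(X)$. By the proof of Theorem~\ref{main}(4), it contains elements which detect individual indecomposable summands. So a description may well be as hard as a classification of the objects of the derived category.

2) In characteristic $p$ we have not determined $Z^i(X)$ for $d-d/p<i<d$. Lemma~\ref{add} still holds there, but the $p$th layer of the Taylor tower need not be connective. We suspect that the trace of $f^p$, which is an additive function of $f$, gives further central elements in this range. We have not proved this.

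3) It is natural to ask for a version of Theorem~\ref{main} for all smooth and proper dg categories, with the lower Serre dimension in place of $d$. The proof of Lemma~\ref{add} suggests how to obtain additivity, since it rests on the vanishing of morphisms into high powers of a shifted Serre functor. What is missing is a substitute for Lemma~\ref{conn}, whose proof uses an affine cover.

\begin{thebibliography}{99}

\bibitem{BGT} A.\ Blumberg, D.\ Gepner and G.\ Tabuada, A universal characterization of higher algebraic $K$-theory, \emph{Geom.\ Topol.} \textbf{17} (2013), 733--838.

\bibitem{BF} R.-O.\ Buchweitz and H.\ Flenner, Global Hochschild (co-)homology of singular spaces, \emph{Adv.\ Math.} \textbf{217} (2008), 205--242.

\bibitem{Cal} A.\ C\u{a}ld\u{a}raru, The Mukai pairing II: the Hochschild--Kostant--Rosenberg isomorphism, \emph{Adv.\ Math.} \textbf{194} (2005), 34--66.

\bibitem{CS} A.\ Canonaco and P.\ Stellari, Non-uniqueness of Fourier--Mukai kernels, \emph{Math.\ Z.} \textbf{272} (2012), 577--588.

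\bibitem{CMNN} D.\ Clausen, A.\ Mathew, N.\ Naumann and J.\ Noel, Descent in algebraic $K$-theory and a conjecture of Ausoni--Rognes, \emph{J.\ Eur.\ Math.\ Soc.} \textbf{22} (2020), 1149--1200.

\bibitem{DM} B.\ Dundas and R.\ McCarthy, Stable $K$-theory and topological Hochschild homology, \emph{Ann.\ Math.} \textbf{140} (1994), 685--701.

\bibitem{Goodwillie} T.\ Goodwillie, Calculus III: Taylor series, \emph{Geom.\ Topol.} \textbf{7} (2003), 645--711.

\bibitem{HNS} Y.\ Harpaz, T.\ Nikolaus and V.\ Saunier, Trace methods for stable categories I: the linear approximation of algebraic $K$-theory, arXiv:2411.04743.

\bibitem{KY} H.\ Krause and Y.\ Ye, On the centre of a triangulated category, \emph{Proc.\ Edinb.\ Math.\ Soc.} \textbf{54} (2011), 443--466.

\bibitem{Linck} M.\ Linckelmann, On graded centres and block cohomology, \emph{Proc.\ Edinb.\ Math.\ Soc.} \textbf{52} (2009), 489--514.

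\bibitem{LM} A.\ Lindenstrauss and R.\ McCarthy, On the Taylor tower of relative $K$-theory, \emph{Geom.\ Topol.} \textbf{16} (2012), 685--750.

\bibitem{Lowen} W.\ Lowen, Hochschild cohomology, the characteristic morphism and derived deformations, \emph{Compos.\ Math.} \textbf{144} (2008), 1557--1580.

\bibitem{HA} J.\ Lurie, \emph{Higher Algebra}, 2017.

\bibitem{SAG} J.\ Lurie, \emph{Spectral Algebraic Geometry}, 2018.

\bibitem{Orlov} D.\ Orlov, Equivalences of derived categories and K3 surfaces, \emph{J.\ Math.\ Sci.} \textbf{84} (1997), 1361--1381.

\bibitem{Rouquier} R.\ Rouquier, Derived categories and algebraic geometry, in \emph{Triangulated Categories}, London Math.\ Soc.\ Lecture Note Ser.\ 375, Cambridge U.\ Press, 2010.

\bibitem{TT} R.\ Thomason and T.\ Trobaugh, Higher algebraic $K$-theory of schemes and of derived categories, in \emph{The Grothendieck Festschrift III}, Birkh\"auser, 1990, pp.\ 247--435.

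\bibitem{Toen} B.\ To\"en, The homotopy theory of dg-categories and derived Morita theory, \emph{Invent.\ Math.} \textbf{167} (2007), 615--667.

\bibitem{TV} B.\ To\"en and G.\ Vezzosi, Alg\`ebres simpliciales $S^1$-\'equivariantes, th\'eorie de de Rham et th\'eor\`emes HKR multiplicatifs, \emph{Compos.\ Math.} \textbf{147} (2011), 1979--2000.

\end{thebibliography}

\end{document}
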